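\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}{Corollary}
\renewcommand{\thecorx}{\Alph{corx}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
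\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Tens}{\mathsf{Tens}}
\newcommand{\BrTens}{\mathsf{BrTens}}
\newcommand{\pr}{\mathsf{Pr}}
\newcommand{\prst}{\mathsf{Pr}^{\mathrm{st}}}
\newcommand{\mor}{\mathsf{Mor}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\BMod}{\mathsf{BMod}}
\newcommand{\mop}{\mathrm{mop}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title[Dualizability beyond fusion categories]{On dualizability beyond fusion
categories in the higher Morita category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct fully dualizable objects in the Morita $3$-category of presentable
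linear tensor categories that are not Morita equivalent to any multifusion
category. They are ordinary abelian categories of modules over a ring. More
precisely, every pointed non-degenerate braided fusion category with positive
rational Gauss sum is the Drinfeld center of a fully dualizable tensor category,
and is trivial in the Morita $4$-category of braided tensor categories. As a
corollary, the map from the Witt group to the Picard group of this $4$-category
has infinite kernel, which answers a question of
Brochier--Jordan--Safronov--Snyder.

Moreover, we show that a rigid tensor category can trivialize such a braided
category only if its Witt class vanishes. Examples with nonzero Witt class
include the line operators of level one Chern--Simons theory for
$\mathrm{Spin}(8)\times SU(3)\times SU(3)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

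This paper shows that the Morita $3$-category of tensor categories has fully
dualizable objects which do not come from fusion categories. Let $\pr$ be the
$2$-category of locally presentable $\C$-linear categories. These are ordinary
categories, with no derived or analytic structure. We work in the higher Morita
categories
\[ \Tens=\mor_1(\pr)\qquad\text{and}\qquad \BrTens=\mor_2(\pr) \]
of $\E_1$- and $\E_2$-algebras in $\pr$, called \emph{tensor categories} and
\emph{braided tensor categories} \cite{Hau,JFS,BJS}.

By the Cobordism Hypothesis \cite{Lur}, the fully dualizable objects of these
categories are the fully extended framed topological field theories (TFTs) of
dimensions three and four with values in them. Scheimbauer--Steffens--Stewart
\cite{SSS}, and independently Bustillo Vazquez \cite{BV}, have given general
criteria for an $\E_n$-algebra to be $(n+1)$-dualizable or invertible. Such
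criteria do not say which objects satisfy them, nor when two of these objects are
Morita equivalent. In other words, they leave open which field theories exist.

One dimension lower the answer is known: by a theorem of Stefanich \cite{Ste},
every fully dualizable object of $\pr$ is finite semisimple. The corresponding
statement for $\Tens$ would be that every fully dualizable tensor category is
Morita equivalent to a multifusion category, so that every three-dimensional TFT
with this target is of Turaev--Viro type. This holds for finite tensor categories
by Douglas--Schommer-Pries--Snyder \cite{DSPS}, and for finite pre-tensor
categories by D\'ecoppet--Stroi\'nski \cite[Corollary 1.3]{DS}, who regard it as a
$3$-categorical form of the ``Bestiary Hypothesis''.

The statement matters for Reshetikhin--Turaev and Chern--Simons theories. The line
operators of such a theory form a non-degenerate braided fusion category $\cB$,
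and its value on a point should have Drinfeld center $\cB$. A fusion category with
this center exists exactly when the class of $\cB$ in the \emph{Witt group} $W$ of
\cite{DMNO} is zero. For nonzero classes, the known proposals leave $\Tens$:
Henriques \cite{Hen} uses von Neumann algebras, and Freed--Scheimbauer--Teleman
\cite{FST} adjoin the missing objects to the $3$-category of fusion categories.
Brochier--Jordan--Safronov--Snyder \cite[Section 4]{BJSS} constructed a
homomorphism
\[ \rho\colon W\longrightarrow\Pic(\BrTens) \]
to the group of invertible objects up to equivalence, and asked whether it is
injective. We show that it is not, and that the expected classification fails.

\subsection{Main results and applications to topological field theories}

A \emph{metric group} $(G,q)$ is a finite abelian group with a non-degenerate
quadratic form $q\colon G\to\C^\times$. It determines a non-degenerate braided
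fusion category $\Vect_G^q$ whose simple objects are invertible; these
\emph{pointed} categories are the line operators of toral Chern--Simons theories.
The Witt class of $\Vect_G^q$ vanishes if and only if there is a \emph{Lagrangian
subgroup}, that is, a subgroup of order $\sqrt{|G|}$ on which $q$ is trivial. The
\emph{Gauss sum} is $\tau(G,q)=\sum_{g\in G}q(g)$.

\begin{thmx}[Theorem \ref{thm:main}]\label{thmx:main}
Let $(G,q)$ be a metric group whose Gauss sum is a positive rational number, and
let $\cB$ be a non-degenerate braided fusion category Witt equivalent to
$\Vect_G^q$. Then there is a tensor category $\cT$, whose underlying category is
that of modules over a $\C$-algebra, such that
\begin{enumerate}
\item $\cT$ is fully dualizable in $\Tens$;
\item there is a braided equivalence $\cB\simeq Z(\cT)$;
\item with this central structure, $\cT$ is an equivalence $\cB\simeq\Vect$ in
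$\BrTens$.
\end{enumerate}
Under the Cobordism Hypothesis, $\cT$ is the value on a point of a fully extended
framed three-dimensional TFT with target $\Tens$ whose category of line operators
is $\cB$.
\end{thmx}

The condition on the Gauss sum is much weaker than the existence of a Lagrangian
subgroup. We therefore obtain a negative answer to the question above.

\begin{corx}[Corollary \ref{cor:kernel}]
The image of $\Vect_G^q$ in $\Pic(\BrTens)$ depends only on $\tau(G,q)$ up to
positive rational factors. The kernel of $\rho$ contains an infinite elementary
abelian $2$-group.
\end{corx}

The usual way to verify dualizability is through rigidity \cite{DSPS,BJS}; see
also \cite[Section 1.2]{SSS}. Our second result shows that the new objects lie
outside the reach of that method, even up to Morita equivalence. Consider a tensor
category with enough compact projectives. It is \emph{cp-rigid} if its compact
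projective objects have left and right duals \cite{BJS}. We call it
\emph{Hom-finite} if the morphism spaces between these objects are
finite-dimensional.

\begin{thmx}[Theorem \ref{thm:rigid} and Corollary \ref{cor:rigid}]\label{thmx:rigid}
If a cp-rigid or Hom-finite tensor category defines an equivalence
$\Vect_G^q\simeq\Vect$ in $\BrTens$, then $(G,q)$ has a Lagrangian subgroup.
Consequently, $\Tens$ has infinitely many Morita classes of fully dualizable
objects that contain no cp-rigid and no Hom-finite tensor category, and in
particular no multifusion category.
\end{thmx}

\subsection{Examples: Chern--Simons theory at level one}\label{sec:examples}

For a prime $p$, let $G_p$ be the additive group of $\mathbb{F}_{p^2}$ with the
form $q(x)=\exp(2\pi i\,\mathrm{Nm}(x)/p)$. The norm vanishes only at zero and
takes each nonzero value $p+1$ times. Hence $G_p$ is anisotropic and
$\tau(G_p)=-p$. For a finite set $S$ of primes, put $G_S=\bigoplus_{p\in S}G_p$.
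If $|S|$ is even and nonzero, then Theorem \ref{thmx:main} applies to $G_S$,
although $G_S$ has no nonzero isotropic element at all.

The first case is $S=\{2,3\}$. Here $G_S$ is the discriminant form of the root
lattice $D_4\oplus A_2\oplus A_2$, so $\cB$ is the category of line operators of
Chern--Simons theory for
\[ \mathrm{Spin}(8)\times SU(3)\times SU(3)\quad\text{at level one.} \]
It has $36$ simple objects and Gauss sum $6$. It is not the center of a fusion
category, but it is the center of a fully dualizable tensor category.

\subsection{Strategy of proof: Lagrangians over the real numbers}

We first solve the problem in the derived setting, and then return to ordinary
categories. The second step is the heart of the paper.

Up to Witt equivalence, $(G,q)$ is the discriminant form of an indefinite
Hermitian lattice $\Lambda$ of rank two over $\Z[\sqrt{-d}]$. On the abelian
surface $A=\C^2/\Lambda$, the Hermitian form twists the convolution product of the
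derived category $D(A)$. The resulting monoidal $\infty$-category $\cC$ satisfies
an Azumaya condition relative to $\Vect_G^q$. However, convolution on a projective
variety has higher cohomology, and the Azumaya condition is a Fourier--Mukai
equivalence. Neither restricts to the abelian category of sheaves.

A line in $\C^2$ which is rational and isotropic would force the Witt class to
vanish, so in our examples there is none. Since the form is indefinite, there are
nevertheless \emph{irrational} isotropic lines. They are not tangent to
subvarieties of $A$, but each pair of them determines a Hermitian form, and this
form can be approximated by the first Chern class of a line bundle. The degree in
which a line bundle has cohomology does not change under small perturbations. This
gives enough control to construct a $t$-structure, after $\cC$ has been replaced
by the bimodules over a suitable algebra. The heart of this $t$-structure is $\cT$.

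\subsection{Outline of the proofs}

The proof of Theorem \ref{thmx:main} has two parts.
\begin{enumerate}
\item A truncation argument. In Section \ref{sec:azumaya} we show that the Azumaya
condition implies the three assertions of the theorem, and that it passes to
categories of bimodules. Theorem \ref{thm:truncation} shows that it passes to the
heart of a $t$-structure if four complexes have no positive cohomology.
\item A geometric argument. In Section \ref{sec:surface} we construct $\cC$ and
express its morphism complexes as traces of cyclic words. In Section
\ref{sec:main} we compute the degree of these traces (Proposition
\ref{prop:words}) and construct an algebra that removes all of their positive
cohomology at once (Proposition \ref{prop:vanishing}).
\end{enumerate}
Theorem \ref{thmx:rigid} is proven in Section \ref{sec:rigid}.

\subsection{A comment on the remaining Witt classes}

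We do not determine the whole kernel of $\rho$. Our method needs an indefinite
Hermitian form, and it says nothing about a single $G_p$ or about Witt classes
that are not pointed. Our field theories are framed, and we do not compare their
partition functions with the Reshetikhin--Turaev invariants.

\subsection{Relation to earlier work}

Freed--Hopkins--Lurie--Teleman \cite{FHLT} approached toral Chern--Simons theory
through twisted convolution of skyscraper sheaves on a torus. The group stack
underlying $\cC$ is Polishchuk's Heisenberg groupoid \cite{Pol}, with an isogeny
in place of his symplectic isomorphism. The idea that an irrational Lagrangian
should give a $t$-structure comes from the work of Polishchuk--Schwarz \cite{PS}
on noncommutative tori. The form in Lemma \ref{lem:polygon} is a Hermitian version
of Thomas's quadratic space for the Maslov index \cite{Tho}. The $t$-structure we
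use is the standard one attached to a compact generator without positive
self-extensions \cite{HKM}, and Proposition \ref{prop:bimodules} is in the spirit
of Schauenburg's theorem on centers of bimodule categories \cite{Sch}. The passage
to the radical quotient in Section \ref{sec:rigid} is related to the method of
\cite{DS}.

Freed--Teleman \cite{FT} proved that a Reshetikhin--Turaev theory with a nonzero
topological boundary theory is of Turaev--Viro type. This is consistent with
Theorem \ref{thmx:main}, which does not provide a boundary theory.

\subsection{Conventions and Notation}\label{sec:conventions}

\begin{enumerate}
\item We write $\prst$ for presentable stable $\C$-linear $\infty$-categories. In
both $\pr$ and $\prst$ the tensor product is $\boxtimes$, and $\Fun$ and $\End$
refer to cocontinuous linear functors. Fusion categories are identified with their
ind-completions.
\item The product of a monoidal category is written $*$ and its unit $\one$. We
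reserve $\otimes$ for tensor products of sheaves and for tensoring with a complex
of vector spaces. We put $e(t)=\exp(2\pi it)$.
\item Gradings are cohomological. A complex is \emph{connective} if it has no
cohomology in positive degrees.
\item $D(X)$ is the derived $\infty$-category of quasi-coherent sheaves, and all
functors on it are derived. For smooth projective varieties,
$D(X)\boxtimes D(Y)\simeq D(X\times Y)\simeq\Fun(D(X),D(Y))$ by \cite{BZFN}. A
\emph{perfect transform} is a functor whose kernel is a perfect complex. Perfect
transforms are closed under composition and adjoints. A natural transformation
between them is invertible if it is so on the skyscraper sheaves $\delta_x$ of
closed points, since a perfect complex with vanishing fibers is zero.
\item We identify a Hermitian form $h$ with the function $x\mapsto h(x,x)$. Its
\emph{index} is the number of negative eigenvalues. A line bundle $L$ on an
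abelian variety has the Hermitian form $h_L(x)=c_1(L)(x,ix)$ on the tangent space.
If $h_L$ is non-degenerate of index $k$, then the cohomology of $L$ is
concentrated in degree $k$ \cite[Section 16]{Mum}.
\end{enumerate}

\section{Azumaya algebras over pointed braided categories}\label{sec:azumaya}

In this section we reduce Theorem \ref{thmx:main} to a construction in $\prst$.

\subsection{Recollection of Morita categories and Witt classes}

Let $\cB$ be an $\E_2$-algebra in $\pr$ or $\prst$. A \emph{$\cB$-central algebra}
is an $\E_1$-algebra $\cT$ with an action of $\cB$ in $\E_1$-algebras. In
particular the action $\cB\boxtimes\cT\to\cT$ is a monoidal functor. In $\pr$ this
structure amounts to a braided functor $\cB\to Z(\cT)$, and it makes $\cT$ a
$1$-morphism $\cB\to\Vect$ of $\BrTens$. The endomorphisms of $\Vect$ in $\BrTens$
form $\Tens$. We use the following results.
\begin{enumerate}[(M1)]
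\item Non-degenerate braided fusion categories are invertible in $\BrTens$. Two
Witt equivalent ones are related by an equivalence whose underlying tensor
category is fusion \cite[Theorem 1.1 and Section 4]{BJSS}.
\item A $\cB$-central algebra $\cT\colon\cB\to\Vect$ has right adjoint
$\cT^{\mop}$. The composite endomorphism of $\Vect$ is
$\cT\boxtimes_\cB\cT^{\mop}$, and left and right multiplication define a monoidal
functor
\[ \overline\Phi\colon\cT\boxtimes_\cB\cT^{\mop}\longrightarrow\End(\cT). \]
If the $1$-morphism $\cT$ is an equivalence, then so are $\overline\Phi$ and
$\cB\to Z(\cT)$ \cite[Sections 2.2 and 2.3]{BJSS}.
\item Braided fusion categories, and fusion categories with central structures,
are the objects and $1$-morphisms of a fully dualizable sub-$4$-category of
$\BrTens$ \cite[Theorem 1.10]{BJS}.
\end{enumerate}

\begin{lem}\label{lem:dualizable}
Let $\cB$ be a braided fusion category and let $\cT\colon\cB\to\Vect$ be an
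equivalence in $\BrTens$. Then $\cT$ is fully dualizable in $\Tens$ and
$\cB\simeq Z(\cT)$.
\end{lem}

\begin{proof}
The second claim is part of (M2). As an endomorphism of $\Vect$, the tensor
category $\cT\simeq\cB\boxtimes_\cB\cT$ is the composite of the regular
$1$-morphism $\cB\colon\Vect\to\cB$ with the given equivalence. By (M3) the
regular $1$-morphism has all iterated adjoints, and so do their units and counits.
Composition with an equivalence preserves this property. For an endomorphism of
the unit object, it is full dualizability.
\end{proof}

The Witt group of metric groups embeds in $W$, and each of its classes has a
unique anisotropic representative \cite[Section 5.3]{DMNO}. An even lattice
$\Gamma$ with dual lattice $\Gamma^\#$ has the \emph{discriminant form}
$q(x)=e(\tfrac12(x,x))$ on $\Gamma^\#/\Gamma$. Enlarging $\Gamma$ to another even
lattice of the same rank is an isotropic reduction of this metric group. Hence its
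Witt class depends only on the rational quadratic form $\tfrac12(x,x)$ on
$\Gamma\otimes\Q$. We call it the Witt class \emph{attached to} that form.

\begin{lem}\label{lem:lattice}
If $\tau(G,q)$ is a positive rational number, then the Witt class of $(G,q)$ is
attached to the diagonal form $\langle a,ad,-c,-cd\rangle$ for some positive
integers $a,c,d$.
\end{lem}

\begin{proof}
By a theorem of Wall \cite{Wall}, $(G,q)$ is the discriminant form of an even
lattice $\Gamma$. Milgram's formula \cite[Appendix 4]{MH} reads
$\tau(G,q)=\sqrt{|G|}\,e(\operatorname{sign}(\Gamma)/8)$. Thus
$|\det\Gamma|=|G|$ is a square and the signature is divisible by $8$. After adding
even unimodular lattices, $\Gamma$ has signature zero and rank at least four.

An indefinite rational form of rank at least five is isotropic
\cite[Chapter IV]{Ser}, and the class attached to a hyperbolic plane is zero. We
may therefore split off hyperbolic planes until we reach
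$\langle a,a',-c,-c'\rangle$, where the entries $a,a',c,c'$ are positive integers
whose product is a square. Take $d=aa'$.
\end{proof}

\subsection{The Azumaya condition}

Fix a metric group $(G,q)$. In the rest of this section $\cB$ is $\Vect_G^q$ when
we work in $\pr$, and its derived category when we work in $\prst$. We write $b_g$
for its simple objects, and also for their images in a $\cB$-central algebra.

\begin{cons}
Let $\cT$ be a $\cB$-central algebra and put $\cT^e=\cT\boxtimes\cT^{\mop}$.
Consider the monoidal functor
\[ \Phi\colon\cT^e\longrightarrow\End(\cT),\qquad
   X\boxtimes Y\longmapsto X*(-)*Y, \]
and let $\Psi$ be its right adjoint. For $g\in G$, let $s_g$ be the
autoequivalence $X\boxtimes Y\mapsto(X*b_g)\boxtimes(b_g^{-1}*Y)$ of $\cT^e$. The
half-braiding of $b_g$ gives an isomorphism $\Phi s_g\simeq\Phi$. The adjoint maps
assemble to a natural transformation
\[ \theta\colon\bigoplus_{g\in G}s_g\longrightarrow\Psi\Phi. \]
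\end{cons}

\begin{defn}
A $\cB$-central algebra in $\pr$ or $\prst$ is \emph{Azumaya} if $\Psi$ is
cocontinuous and conservative and $\theta$ is invertible.
\end{defn}

\begin{lem}\label{lem:monadic}
A $\cB$-central algebra $\cT$ in $\pr$ is Azumaya if and only if $\overline\Phi$
is an equivalence.
\end{lem}

\begin{proof}
The product $\cB\boxtimes\cB\to\cB$ identifies the bimodule category $\cB$ with
the modules over the algebra $\bigoplus_gb_g\boxtimes b_g^{-1}$. By base change,
$\pi\colon\cT^e\to\cT\boxtimes_\cB\cT^{\mop}$ is the free module functor of the
monad $\bigoplus_gs_g$. In particular its right adjoint $\pi^R$ is cocontinuous
and conservative. We have $\Phi=\overline\Phi\pi$ and
$\Psi=\pi^R\overline\Phi{}^R$, and $\theta$ is the map
$\pi^R\pi\to\pi^R\overline\Phi{}^R\overline\Phi\pi$ induced by the unit. So $\cT$
is Azumaya if $\overline\Phi$ is an equivalence.

Conversely, let $\cT$ be Azumaya. Then $\overline\Phi{}^R$ is cocontinuous and
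conservative, and the unit $\id\to\overline\Phi{}^R\overline\Phi$ is invertible on
the image of $\pi$. This image generates under colimits, so the unit is
invertible. An adjunction with invertible unit and conservative right adjoint is
an equivalence.
\end{proof}

\begin{prop}\label{prop:trivialization}
Let $\cT$ be an Azumaya $\cB$-central algebra in $\pr$ whose underlying category
is $\Mod_E$ for a nonzero $\C$-algebra $E$. Then $\cT\colon\cB\to\Vect$ is an
equivalence in $\BrTens$.
\end{prop}

\begin{proof}
We first show that $\End(\cT)$ is Morita equivalent to $\Vect$. The category $\cT$
is dualizable in $\pr$, so $\cT\boxtimes\cT^\vee\simeq\End(\cT)$. It remains to
see that the evaluation
$\epsilon\colon\cT^\vee\boxtimes_{\End(\cT)}\cT\to\Vect$ is an equivalence. By the
triangle identity, $\cT\boxtimes\epsilon$ is one. For any $\mathcal X\in\pr$, the
category $\cT\boxtimes\mathcal X$ consists of the $E$-modules in $\mathcal X$, and
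the adjunction $\epsilon\dashv\epsilon^R$ lifts to $E$-modules. Its unit and
counit are therefore invertible on all objects of the form $E\otimes X$. Since
$E\neq0$, every $X$ is a retract of $E\otimes X$. Hence $\epsilon$ is an
equivalence.

Now pass to the homotopy $1$-category of $\BrTens$, and write
$f=\cT\colon\cB\to\Vect$ and $f'=\cT^{\mop}\colon\Vect\to\cB$. By (M2), Lemma
\ref{lem:monadic} and the previous paragraph, $ff'=\id$. By (M1) the object $\cB$
is invertible, so $f'f=\sigma\boxtimes\id_\cB$ for an endomorphism $\sigma$ of the
unit object. Then $\id=f(f'f)f'=\sigma\boxtimes ff'=\sigma$, and so $f'f=\id$.
\end{proof}

\subsection{Passing to bimodules}

Let $\cT$ be a $\cB$-central algebra in $\pr$ or $\prst$, and let $J$ be an
algebra in $\cT$. The category $\cS=\BMod_J(\cT)$ of $J$-bimodules is monoidal
under the relative product $*_J$. The monoidal functor $\cB\boxtimes\cT\to\cT$
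takes $\one\boxtimes J$ to $J$. It therefore induces a monoidal functor
$\cB\boxtimes\cS\to\cS$, and in this way $\cS$ is again $\cB$-central. Let
$U\colon\cS\to\cT$ be the forgetful functor and $F(X)=J*X*J$ its left adjoint.

\begin{prop}\label{prop:bimodules}
If $\cT$ is Azumaya, then so is $\cS$.
\end{prop}

\begin{proof}
The functor $\Phi_\cT$ takes the algebra $J\boxtimes J$ to the monad $UF$, whose
category of modules is $\cS$. The descriptions of tensor products with, and
functors out of, a category of modules \cite[Theorems 4.8.4.1 and 4.8.4.6]{HA}
give
\[ \cS^e\simeq\BMod_{J\boxtimes J}(\cT^e),\qquad
   \End(\cS)\simeq\BMod_{UF}(\End(\cT)). \]
The forgetful functors are $U\boxtimes U$ and $K\mapsto UKF$. For $X,Y\in\cS$ and
$Z\in\cT$ we have
\begin{equation}\label{eq:sandwich}
U(X*_JFZ*_JY)\simeq UX*Z*UY,
\end{equation}
which identifies $\Phi_\cS$ with the functor induced by $\Phi_\cT$ on bimodules.
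The lax monoidal functor $\Psi_\cT$ induces its right adjoint $\Psi_\cS$, and the
unit of this adjunction lies over the unit of $\Phi_\cT\dashv\Psi_\cT$.

The action of $\cB$ on $\cS$, together with its monoidal structure, is induced by
the action on $\cT$. Hence the functors $s_g$ for $\cS$ lie over those for $\cT$,
and \eqref{eq:sandwich} identifies the two isomorphisms $\Phi s_g\simeq\Phi$. It
follows that $\theta_\cS$ lies over $\theta_\cT$. As the forgetful functors are
cocontinuous and conservative, $\cS$ is Azumaya.
\end{proof}

\subsection{Truncation}

\begin{thm}[Truncation argument]\label{thm:truncation}
Let $\cS$ be an Azumaya $\cB$-central algebra in $\prst$ with a compact generator
$Q\neq0$. Let $K_Q\in\End(\cS)$ be the functor $\RHom(Q,-)\otimes Q$. Suppose that
the following complexes are connective:
\begin{enumerate}
\item $\RHom(Q,Q)$;
\item $\RHom(Q,Q*Q)$;
\item $\RHom(Q,b_g)$ for all $g\in G$;
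\item $\RHom_{\End(\cS)}(Q*(-)*Q,\,K_Q)$.
\end{enumerate}
Then $E=H^0\RHom(Q,Q)$ is nonzero, and $\Mod_E$ is an Azumaya $\cB$-central
algebra in $\pr$.
\end{thm}

\begin{proof}
Put $\widetilde E=\RHom(Q,Q)$. The functor $\RHom(Q,-)$ identifies $\cS$ with the
derived category of $\widetilde E$. By (1) there is a $t$-structure on $\cS$ with
heart $\cT=\Mod_E$, whose connective part $\cS^{\leq0}$ is generated by $Q$ under
colimits \cite[Sections 7.1.1 and 7.1.2]{HA}. The identity of $Q$ is nonzero, so
$E\neq0$.

By (2) the subcategory $\cS^{\leq0}$ is closed under $*$. By (3) it contains the
unit and all $b_g$. So it is a central algebra over the connective part of $\cB$.
Passing to discrete objects is a symmetric monoidal operation on presentable
$\infty$-categories. It makes $\cT$ a $\cB$-central algebra in $\pr$, with product
$H^0(X*Y)$.

The categories $\cS^e$ and $\End(\cS)$ are the derived categories of the
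connective algebras $\widetilde E\otimes\widetilde E$ and
$\widetilde E^{\mathrm{op}}\otimes\widetilde E$. The free modules of rank one are
$Q\boxtimes Q$ and $K_Q$, and the hearts are $\cT^e$ and $\End(\cT)$. A connective
object $K$ of $\End(\cS)$ is a functor preserving $\cS^{\leq0}$, and its
truncation is the functor $H^0\circ K|_\cT$. Hence $\Phi_\cS$ is right $t$-exact,
and $\Phi_\cT=H^0\Phi_\cS$ on the heart.

It follows that $\Psi_\cS$ is left $t$-exact. Condition (4) says that
$\Psi_\cS(K_Q)$ is connective. Since $\Psi_\cS$ is cocontinuous, it is also right
$t$-exact. Its restriction to the hearts is therefore right adjoint to $\Phi_\cT$,
and is cocontinuous and conservative. Finally, on the heart we have
$\Psi_\cT\Phi_\cT=H^0\Psi_\cS\Phi_\cS$ and $\theta_\cT=H^0\theta_\cS$, so
$\theta_\cT$ is invertible.
\end{proof}

\section{Twisted convolution on an abelian surface}\label{sec:surface}

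Fix positive integers $a,c,d$. Put
\[ V=\C^2,\qquad\Lambda=\Z[\sqrt{-d}]^2,\qquad A=V/\Lambda,\qquad
   H(x,y)=a\,x_1\bar y_1-c\,x_2\bar y_2. \]
The surface $A$ is the square of an elliptic curve with complex multiplication.
Let $N$ be a positive even square, which will be taken large in Section
\ref{sec:main}, and put $\beta=N\re H$. This is a real symmetric bilinear form on
$V$. It is invariant under multiplication by $i$ and takes even integer values on
$\Lambda$. From now until the proof of Theorem \ref{thm:main},
\begin{equation}\label{eq:metric}
G=\{g\in V:2\beta(g,\Lambda)\subset\Z\}/\Lambda\ \subset A,\qquad
q(g)=e(\beta(g,g)).
\end{equation}
This is the discriminant form of $(\Lambda,2\beta)$. Since $N$ is a square, its
Witt class is the one attached to $\langle a,ad,-c,-cd\rangle$.

\subsection{The Heisenberg groupoid}

\begin{cons}\label{cons:biextension}
Take the trivial line bundle on $V\times V$, with frame $s(x,y)$ and connection
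$\nabla s=-2\pi i\,\beta(dx,y)\,s$. The identifications
\[ s(x+\lambda,y)=s(x,y),\qquad s(x,y+\lambda)=e(-\beta(x,\lambda))\,s(x,y)
   \qquad(\lambda\in\Lambda) \]
are consistent and preserve $\nabla$. They define a line bundle $\cL$ with
connection on $A\times A$. Its first Chern form takes the value
$\beta(x',y)-\beta(x,y')$ on the pair of vectors $(x,y),(x',y')$. This form has
type $(1,1)$, so $\cL$ is holomorphic, hence algebraic, and
\begin{equation}\label{eq:hL}
h_\cL(x,y)=2\beta(ix,y)=N\re\Omega(x,y),\qquad\text{where }\Omega=2iH.
\end{equation}
Multiplication of frames defines isomorphisms
\[ \cL_{x,y}\otimes\cL_{x',y}\cong\cL_{x+x',y},\qquad
   \cL_{x,y}\otimes\cL_{x,y'}\cong\cL_{x,y+y'}. \]
They preserve connections, so they are algebraic. Every diagram built from them
commutes, because they preserve frames.
\end{cons}

\begin{lem}\label{lem:biextension}
\begin{enumerate}
\item The restriction of $\cL$ to the diagonal is trivial.
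\item For $g\in A$, the line bundles $\cL_{g,-}$ and $\cL_{-,g}$ lie in
$\Pic^0(A)$. They are isomorphic if and only if $g\in G$.
\item The formula $\gamma_{g,x}\,s(g,x)=e(\beta(x,g))\,s(x,g)$ defines an
isomorphism $\cL_{g,x}\cong\cL_{x,g}$ on $G\times A$. It is multiplicative in both
variables, and $\gamma_{g,g}=q(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
The section $e(\tfrac12\beta(x,x))\,s(x,x)$ is flat. It is $\Lambda$-periodic
because $\beta$ is even on $\Lambda$, which proves (1).

For fixed $g\in V$, the sections $s(g,x)$ and $e(\beta(x,g))\,s(x,g)$ are flat in
$x$. Under $x\mapsto x+\lambda$ they are multiplied by $e(-\beta(g,\lambda))$ and
$e(\beta(g,\lambda))$ respectively. Two flat unitary line bundles on $A$ are
holomorphically isomorphic if and only if their holonomies agree, which proves
(2). Neither section changes under $g\mapsto g+\lambda$, and (3) follows.
\end{proof}

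\begin{cons}\label{cons:convolution}
Let $\mathcal H$ be the group stack $A\times B\mathbb G_m$ with product
\[ (x,\ell)\cdot(y,\ell')=(x+y,\ \ell\otimes\ell'\otimes\cL_{x,y}), \]
and with the associator given by Construction \ref{cons:biextension}. Let
$\mathcal G\subset\mathcal H$ be the preimage of $G$. The isomorphisms $\gamma$
make $\mathcal G$ braided and lift the inclusion to a braided functor into the
center of $\mathcal H$. Thus $\mathcal H$ is a $\mathcal G$-central algebra in the
$(2,1)$-category of stacks.

On perfect stacks, $D(-)$ with pushforward is a symmetric monoidal functor to
$\prst$ \cite{BZFN}. So $D(\mathcal H)$ is a $D(\mathcal G)$-central algebra. Both
are products of monoidal categories indexed by the weights of $\mathbb G_m$. We
keep the factor $\cC=D(A)$ on which the product is
\[ X*Y=m_*\bigl((X\boxtimes Y)\otimes\cL\bigr), \]
where $m$ is the addition of $A$. Its unit is $\delta_0$. The corresponding factor
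of $D(\mathcal G)$ has simple objects $b_g=\delta_g$ with self-braiding
$\gamma_{g,g}=q(g)$, so it is the derived category $\cB$ of $\Vect_G^q$. Thus
$\cC$ is a $\cB$-central algebra in $\prst$.
\end{cons}

\begin{prop}\label{prop:derived}
The $\cB$-central algebra $\cC$ is Azumaya.
\end{prop}

\begin{proof}
The object $X*Z*Y$ is the pushforward along $(x,z,y)\mapsto x+z+y$ of
$X\boxtimes Z\boxtimes Y$, twisted by
\[ \cL_{x,y}\otimes\cL_{x,z}\otimes\cL_{z,y}\cong
   \cL_{x,y}\otimes\bigl(\cL_{x,z}\otimes\cL_{z,x}^{-1}\bigr)\otimes\cL_{z,u},
   \qquad u=x+y. \]
Identify both $\cC^e$ and $\End(\cC)$ with $D(A\times A)$. Then $\Phi$ is the
composite of three functors:
\begin{itemize}
\item tensoring with $\cL_{x,y}$, followed by the change of coordinates
$(x,y)\mapsto(x,u)$;
\item the transform in the first variable with kernel
$\cL_{x,z}\otimes\cL_{z,x}^{-1}$;
\item tensoring with $\cL_{z,u}$, followed by the change of coordinates
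$(z,u)\mapsto(z,z+u)$.
\end{itemize}
The first and third are equivalences. The kernel of the second is the pullback of
the Poincar\'e bundle along a homomorphism $\psi\colon A\to\widehat A$ to the dual
abelian surface. By Lemma \ref{lem:biextension}(2), $\psi$ is an isogeny with
kernel $G$. So the second functor is $(\psi\times\id)_*$ followed by Mukai's
equivalence \cite{Muk}.

Since $\psi$ is finite, \'etale and surjective, the right adjoint of
$(\psi\times\id)_*$ is $(\psi\times\id)^*$, which is cocontinuous and
conservative. Hence so is $\Psi$, and
\[ \Psi\Phi(\delta_x\boxtimes\delta_y)\simeq
   \bigoplus_{g\in G}\delta_{x+g}\boxtimes\delta_{y-g}. \]
The $g$-th component of $\theta$ maps
$s_g(\delta_x\boxtimes\delta_y)\simeq\delta_{x+g}\boxtimes\delta_{y-g}$ to this
sum. It is nonzero, being adjoint to an isomorphism of nonzero objects, so it is
an isomorphism onto the $g$-th summand. Thus $\theta$ is a transformation of
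perfect transforms which is invertible on skyscrapers. It is therefore invertible.
\end{proof}

\subsection{Traces and duals}

\begin{nota}
Let $\iota$ be the inversion of $A$. For $X\in\cC$ put $\Tr(X)=X|_0[-1]$, the
shifted derived fiber at the origin. If $X$ is perfect with $\cO_A$-linear dual
$X^\vee$, put $X^\dagger=\iota^*X^\vee[1]$.
\end{nota}

\begin{lem}\label{lem:trace}
Let $X,Y,Z\in\cC$, with $X$ perfect. There are equivalences, natural in $Y$ and
$Z$,
\begin{enumerate}
\item $\Tr(Y*Z)\simeq R\Gamma(A,\iota^*Y\otimes Z)[-1]\simeq\Tr(Z*Y)$;
\item $\RHom(X,Y)\simeq\Tr(X^\dagger*Y)$;
\item $\RHom_{\End(\cC)}\bigl(X*(-)*X,\ \Tr(Y*-)\otimes Z\bigr)
       \simeq\Tr(Y*X^\dagger*Z*X^\dagger)$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) follows from base change and Lemma \ref{lem:biextension}(1), and (2)
follows from (1). Since $A$ is a smooth surface, we also have
$\RHom(\one,Y)\simeq Y|_0[-2]=\Tr(Y)[-1]$.

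We claim that $X^\dagger[1]$ is both a left and a right dual of $X$. Let $R$ be
the right adjoint of the perfect transform $X*(-)$. The canonical map
$R(\one)*Y\to R(Y)$ is a transformation of perfect transforms. It is invertible
for $Y=\delta_y$, because $\delta_y$ is an invertible object of $\cC$. So it is
always invertible, and $R(\one)$ is a dual of $X$. Moreover
\[ \Tr(X^\dagger*Y)\simeq\RHom(X,Y)\simeq\RHom(\one,R(\one)*Y)
   \simeq\Tr(R(\one)[-1]*Y). \]
The pairing in (1) identifies $D(A)$ with $\Fun(D(A),D(\mathrm{pt}))$, so
$R(\one)\simeq X^\dagger[1]$. The argument for the other dual is the same.

By the claim, the left side of (3) is $\RHom(\id,\Tr(Y*-)\otimes Z')$ with
$Z'=X^\dagger*Z*X^\dagger[2]$. The kernels of these two functors are $\cO_\Delta$
and $\iota^*Y\boxtimes Z'[-1]$. The diagonal has codimension two and trivial
normal bundle, so the complex is
\[ R\Gamma(A,\iota^*Y\otimes Z')[-3]\simeq\Tr(Y*Z')[-2]
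   =\Tr(Y*X^\dagger*Z*X^\dagger).\qedhere \]
\end{proof}

\section{Full dualizability with nonzero Witt class}\label{sec:main}

We now prove the main theorem, in the following form.

\begin{thm}\label{thm:main}
Let $\cB'$ be a non-degenerate braided fusion category which is Witt equivalent to
the category of a metric group with positive rational Gauss sum. Then there is an
equivalence $\cT'\colon\cB'\to\Vect$ in $\BrTens$ whose underlying category is the
category of modules over a $\C$-algebra. The tensor category $\cT'$ is fully
dualizable in $\Tens$, and $\cB'\simeq Z(\cT')$.
\end{thm}

We will apply Theorem \ref{thm:truncation} to the bimodules over an algebra
$J\in\cC$. By Lemma \ref{lem:trace}, its four complexes are traces of cyclic
words. We begin by computing the degree of such traces for words in line bundles.

\subsection{The geometric argument}

The words will be arbitrarily long, so we need an estimate that is uniform in
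their length.

\begin{lem}\label{lem:polygon}
Let $\mu_1,\dots,\mu_m$ be real numbers, indexed cyclically, with
$|\mu_j-\mu_{j+1}|\geq1$ for all $j$. On the subspace
$T=\{t\in\C^m:\sum_jt_j=0=\sum_j\mu_jt_j\}$ consider the Hermitian form
\[ h(t)=\sum_{j<l}(\mu_l-\mu_j)\re(t_j\bar t_l). \]
Then $h$ is non-degenerate of index $\#\{j\in\Z/m:\mu_j<\mu_{j+1}\}-1$. Its
eigenvalues with respect to the standard norm have absolute value at least $1/4$.
\end{lem}

\begin{proof}
Put $y_j=t_1+\dots+t_j$ and $\kappa_j=\mu_j-\mu_{j+1}$. Then $y_0=y_m=0$, and
\[ h(t)=\sum_j\mu_j\re\bigl(\bar t_j(y_{j-1}+y_j)\bigr)
       =\sum_j\mu_j\bigl(|y_j|^2-|y_{j-1}|^2\bigr)=\sum_j\kappa_j|y_j|^2. \]
The condition $\sum_j\mu_jt_j=0$ becomes $\sum_j\kappa_jy_j=0$. The line $\ell$ of
constant vectors is isotropic for the non-degenerate form
$\sum_j\kappa_j|y_j|^2$ on $\C^m$, and $t\mapsto y$ is an isometry from $(T,h)$ to
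$\ell^\perp/\ell$. Passing to $\ell^\perp/\ell$ removes one positive and one
negative direction. This gives the index.

Let $S\colon T\to T$ be the self-adjoint operator representing $h$. Given
$t\in T$, choose $w\in\C^m$ with $w_j-w_{j+1}=\kappa_jy_j$ for all $j\in\Z/m$.
This is possible since $\sum_j\kappa_jy_j=0$. For $t'\in T$ we get
\[ h(t,t')=\sum_j(w_j-w_{j+1})\bar y'_j=\sum_jw_j\bar t'_j. \]
So $St$ is the orthogonal projection of $w$ to $T$. Define an operator $\mathsf D$
on $\C^m$ by
\[ (\mathsf Dw)_j=\frac{w_j-w_{j+1}}{\kappa_j}-\frac{w_{j-1}-w_j}{\kappa_{j-1}}. \]
It sends $w$ to $t$. It annihilates the constant vectors and $(\mu_j)_j$, which
span the orthogonal complement of $T$. Hence $\mathsf DSt=t$. Now $\mathsf D$ is
the product of two cyclic difference operators and a diagonal operator of norm at
most one, so $\|\mathsf D\|\leq4$. Therefore $\|St\|\geq\|t\|/4$.
\end{proof}

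We now use that $H$ is indefinite. The skew-Hermitian form $\Omega=2iH$ has a
basis $v,v'$ of isotropic vectors with $\Omega(v,v')=1$. We do not require it to
be rational. For $\mu\in\R$ put $v_\mu=v+\mu v'$, so that
$\Omega(v_\mu,v_\nu)=\nu-\mu$.

\begin{defn}
For real numbers $\mu\neq\nu$, define a Hermitian form on $V$ by
\[ h_{\mu,\nu}(tv_\mu+t'v_\nu)=(\nu-\mu)\re(t\bar t'). \]
A line bundle $L$ on $A$ has \emph{type} $(\mu,\nu)$ if
\[ \bigl|N^{-1}h_L(x)-h_{\mu,\nu}(x)\bigr|\leq\tfrac15\bigl(|t|^2+|t'|^2\bigr)
   \qquad\text{for all }x=tv_\mu+t'v_\nu. \]
An \emph{outer letter} is an object $L[1]$ with $L$ of type $(0,3)$. An
\emph{inner letter} is either an object $L[1]$ with $L$ of type $(1,2)$, or a line
bundle of type $(2,1)$.
\end{defn}

\begin{rmk}\label{rmk:letters}
Having a given type depends only on $h_L$. It is therefore unchanged by
translation, by $\iota^*$, and by tensoring with $\Pic^0(A)$. Also
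$h_{\nu,\mu}=-h_{\mu,\nu}$. Hence, if $X$ is an inner letter, then so are
$X^\dagger$ and $X*\delta_g$.
\end{rmk}

\begin{lem}\label{lem:generator}
For $N$ large enough there is a line bundle $L_0$ of type $(0,3)$, and $\cC$ has a
compact generator $P$ which is a finite direct sum of inner letters.
\end{lem}

\begin{proof}
By the Appell--Humbert theorem, every Hermitian form whose imaginary part is
integral on $\Lambda$ is of the form $h_L$. This includes all Hermitian matrices
with entries in $d^{-1/2}\Z[\sqrt{-d}]$, which form a full lattice in the real
vector space of Hermitian forms. So there are line bundles $L_0$ and $M$ for which
$h_{L_0}-Nh_{0,3}$ and $h_M-Nh_{1,2}$ are bounded independently of $N$.

Fix a very ample line bundle $\cO(1)$ on $A$. For large $N$, the bundle $L_0$ has
type $(0,3)$ and the bundles $M$, $M(1)$, $M(2)$ have type $(1,2)$. On a
projective surface, three consecutive powers of a very ample line bundle generate
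the derived category \cite{Orl}. Take $P=(M\oplus M(1)\oplus M(2))[1]$.
\end{proof}

We fix such $N$, $L_0$ and $P$.

\begin{prop}\label{prop:words}
Let $X_1,\dots,X_n$ be letters, $n\geq1$, such that in the cyclic order every
inner letter is followed by an outer letter. Then $\Tr(X_1*\dots*X_n)$ is
concentrated in degree zero.
\end{prop}

\begin{proof}
Let $L_i$ be the line bundle underlying $X_i$, and let $(\mu_{2i-1},\mu_{2i})$ be
its type. Let $k$ be the number of letters that carry a shift. On the abelian
variety $A_0=\{x\in A^n:\sum_ix_i=0\}$ consider the line bundle
\[ L=(L_1\boxtimes\dots\boxtimes L_n)\otimes\bigotimes_{i<j}\cL_{x_i,x_j}. \]
Then $\Tr(X_1*\dots*X_n)\simeq R\Gamma(A_0,L)[k-1]$. It suffices to show that
$h_L$ is non-degenerate of index $k-1$.

Write $x_i=t_{2i-1}v_{\mu_{2i-1}}+t_{2i}v_{\mu_{2i}}$. This identifies the tangent
space of $A_0$ with the space $T$ of Lemma \ref{lem:polygon}, for $m=2n$, and
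\[ \sum_ih_{\mu_{2i-1},\mu_{2i}}(x_i)+\sum_{i<j}\re\Omega(x_i,x_j)=h(t). \]
By \eqref{eq:hL} and the definition of type,
$|N^{-1}h_L(t)-h(t)|\leq\|t\|^2/5$.

Of two cyclically consecutive letters, at least one is outer. Hence
$\mu_{2i}=3$ or $\mu_{2i+1}=0$, and in both cases $\mu_{2i}-\mu_{2i+1}\geq1$.
Within a letter, the two numbers differ by at least one, and
$\mu_{2i-1}<\mu_{2i}$ exactly when $X_i$ carries a shift. So Lemma
\ref{lem:polygon} applies, and $h$ has index $k-1$. Its eigenvalues have absolute
value at least $1/4>1/5$. Thus $h_L$ is non-degenerate of the same index.
\end{proof}

\subsection{An algebra that removes higher cohomology}

Proposition \ref{prop:words} can fail when two inner letters are adjacent, as
they are in $\RHom(P,P)$. We now construct an algebra which, inserted between two
letters, has the same effect on connectivity as a nonempty string of outer
letters.

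\begin{cons}\label{cons:algebra}
Let $\mathsf F\colon D(\widehat A)\to D(A)$ be the Fourier--Mukai transform. It
takes the skyscraper at $\alpha\in\widehat A$ to the line bundle $\alpha$, and it
takes $\cO_{\widehat A}$ to $\delta_0[-2]$ \cite{Muk}. Put
\[ \Theta(\cF)=L_0\otimes\mathsf F(\cF)[1]. \]
Then each $\Theta(\delta_\alpha)$ is an outer letter, and
$\Theta(\cO_{\widehat A}[1])\simeq\one$.

Choose two hyperplane sections of $\widehat A$ with finite intersection $\Sigma$.
Let $j$ be the inclusion of $\widehat A\setminus\Sigma$, which is the union of two
affine open sets. The local cohomology of $\cO$ along $\Sigma$ is a single sheaf
$\mathcal H^2_\Sigma$ in degree two, so there is a cofiber sequence
$\cO[1]\to j_*\cO[1]\to\mathcal H^2_\Sigma$. Applying $\Theta$ gives a cofiber
sequence
\[ \one\longrightarrow I\longrightarrow C,\qquad
   I=\Theta(j_*\cO[1]),\quad C=\Theta(\mathcal H^2_\Sigma). \]
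Let $J$ be the free $\E_1$-algebra in $\cC$ on the pointed object $\one\to I$.
This is the analog of the James construction.
\end{cons}

\begin{lem}\label{lem:james}
The object $J$ is the colimit of a sequence $J_0\to J_1\to\cdots$ with
$J_0=\one$, $J_1=I$ and $J_n/J_{n-1}\simeq C^{*n}$.
\end{lem}

\begin{proof}
This is the usual James filtration. Consider sequences in $\cC$, with Day
convolution. Let $J_\bullet$ be the free algebra on the pointed sequence
$I_\bullet=(\one\to I=I=\cdots)$. The colimit and the associated graded are
cocontinuous monoidal functors, so they preserve free algebras on pointed objects.
Hence $J_\bullet$ has colimit $J$, and its associated graded is the tensor algebra
on $C$ placed in weight one. The map $I_\bullet\to J_\bullet$ is invertible on the
graded pieces of weights zero and one, so $J_1\simeq I$.
\end{proof}

\begin{prop}\label{prop:vanishing}
The algebra $J$ is nonzero. For all inner letters $Z_1,\dots,Z_r$ with $r\geq1$,
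the complex
\[ \Tr(Z_1*J*Z_2*J*\dots*Z_r*J) \]
is connective.
\end{prop}

\begin{proof}
Consider a word in inner letters and objects
$\Theta(\cF_1),\dots,\Theta(\cF_k)$, in which each inner letter is cyclically
followed by one of the $\Theta(\cF_i)$. Its trace is a perfect transform of
$\cF_1\boxtimes\dots\boxtimes\cF_k$. It therefore has the form
\begin{equation}\label{eq:family}
R\Gamma\bigl(\widehat A^k,\ \mathcal V\otimes
(\cF_1\boxtimes\dots\boxtimes\cF_k)\bigr)
\end{equation}
for a perfect complex $\mathcal V$. We obtain the fibers of $\mathcal V$ at closed
points by taking the $\cF_i$ to be skyscrapers. By Proposition \ref{prop:words}
they are concentrated in degree zero. So $\mathcal V$ is a vector bundle.

Call a sheaf on $\widehat A$ \emph{affine} if it is the pushforward of a
quasi-coherent sheaf on an affine open set. If all $\cF_i$ are affine, then
\eqref{eq:family} is the cohomology of a sheaf on an affine variety, so it lies in
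degree zero. The sheaf $\mathcal H^2_\Sigma$ is affine, because $\Sigma$ lies in
an affine open set. By Mayer--Vietoris, $j_*\cO[1]$ is the cofiber of a map from a
sum of two affine sheaves to an affine sheaf. Hence \eqref{eq:family} is
connective whenever each $\cF_i$ is $\mathcal H^2_\Sigma$ or $j_*\cO[1]$.

Connective complexes are closed under extensions and colimits. By Lemma
\ref{lem:james}, we may therefore prove the second assertion after replacing each
copy of $J$ by $I$ or by some $C^{*n}$ with $n\geq2$. This is the case just
treated.

For the first assertion, consider $\Tr(\Theta(\delta_0)*J)$. It is filtered, with
graded pieces $\Tr(\Theta(\delta_0)*C^{*n})$ for $n\geq0$. These all lie in degree
zero, since $\delta_0$ and $\mathcal H^2_\Sigma$ are affine. So the first step
$\Tr(\Theta(\delta_0))=L_0|_0\cong\C$ injects into
$H^0\Tr(\Theta(\delta_0)*J)$. Thus $J\neq0$.
\end{proof}

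\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:lattice} we can choose $a,c,d$ so that $\cB'$ is Witt equivalent
to the category $\Vect_G^q$ of \eqref{eq:metric}, for every $N$. Take $N$ and $P$
as in Lemma \ref{lem:generator}, and $J$ as in Construction \ref{cons:algebra}.

By Propositions \ref{prop:derived} and \ref{prop:bimodules}, the central algebra
$\cS=\BMod_J(\cC)$ is Azumaya. The free bimodule $Q=FP$ is a compact generator of
$\cS$, and it is nonzero because $J\neq0$. By Lemma \ref{lem:trace}(2), the first
three complexes of Theorem \ref{thm:truncation} are
\[ \Tr(P^\dagger*J*P*J),\qquad\Tr(P^\dagger*J*P*J*P*J),\qquad
   \Tr\bigl((P^\dagger*\delta_g)*J\bigr). \]
For the fourth, note that $Q*_J(-)*_JQ\simeq F\circ(P*(-)*P)\circ U$. By
adjunction the complex is $\RHom_{\End(\cC)}(P*(-)*P,\,UK_QF)$. Parts (1) and (2)
of Lemma \ref{lem:trace} give
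\[ UK_QF(X)=\RHom(P,J*X*J)\otimes(J*P*J)
   \simeq\Tr(J*P^\dagger*J*X)\otimes(J*P*J). \]
By parts (3) and (1), the fourth complex is therefore
\[ \Tr(P^\dagger*J*P^\dagger*J*P*J*P^\dagger*J). \]
By Remark \ref{rmk:letters}, the objects $P$, $P^\dagger$ and
$P^\dagger*\delta_g$ are finite direct sums of inner letters. So all four
complexes are connective, by Proposition \ref{prop:vanishing}.

Theorem \ref{thm:truncation} now gives an Azumaya algebra $\cT=\Mod_E$ in $\pr$,
with $E\neq0$. By Proposition \ref{prop:trivialization} it is an equivalence
$\Vect_G^q\to\Vect$ in $\BrTens$. By (M1) there is an equivalence
$\mathcal A\colon\cB'\to\Vect_G^q$ with $\mathcal A$ a fusion category. Let
$\cT'=\mathcal A\boxtimes_{\Vect_G^q}\cT$ be the composite. As in the proof of
Lemma \ref{lem:monadic}, it is the category of modules over a cocontinuous monad
on $\mathcal A\boxtimes\cT$. It therefore has a compact projective generator, and
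is the category of modules over a $\C$-algebra. The remaining assertions follow
from Lemma \ref{lem:dualizable}.
\end{proof}

\subsection{The kernel of the map from the Witt group}

\begin{cor}\label{cor:kernel}
If $\tau(G,q)/\tau(G',q')$ is a positive rational number, then $\Vect_G^q$ and
$\Vect_{G'}^{q'}$ are equivalent in $\BrTens$. The kernel of $\rho$ contains an
infinite elementary abelian $2$-group.
\end{cor}

\begin{proof}
The Gauss sum of $(G,q)\oplus(G',q'^{-1})$ is
$\tau(G,q)\overline{\tau(G',q')}=|G'|\,\tau(G,q)/\tau(G',q')$. So Theorem
\ref{thm:main} applies to the difference of the two Witt classes, which proves the
first claim.

The metric groups $G_S$ of Section \ref{sec:examples} are anisotropic and pairwise
non-isomorphic, so their Witt classes are distinct. Since $-1$ is a norm from
$\mathbb F_{p^2}$, each class $[G_p]$ has order two. The classes $[G_S]$ with
$|S|$ even thus form an infinite elementary abelian $2$-group. It lies in the
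kernel by Theorem \ref{thm:main}.
\end{proof}

\section{The role of rigidity}\label{sec:rigid}

In this section we show that the examples with nonzero Witt class cannot be made
rigid or finite. As in Section \ref{sec:azumaya}, $(G,q)$ is an arbitrary metric
group and $\cB=\Vect_G^q$.

\subsection{Rigid trivializations}

\begin{thm}\label{thm:rigid}
Let $\cT\colon\cB\to\Vect$ be an equivalence in $\BrTens$. If $\cT$ is cp-rigid or
Hom-finite, then $(G,q)$ has a Lagrangian subgroup.
\end{thm}

\begin{proof}
By (M2) and Lemma \ref{lem:monadic}, $\cT$ is nonzero and Azumaya. Let
$\mathcal P$ be its category of compact projective objects. Then $\cT$, $\cT^e$
and $\End(\cT)$ are the categories of modules over $\mathcal P$,
$\mathcal P\otimes\mathcal P$ and $\mathcal P^{\mathrm{op}}\otimes\mathcal P$.

\emph{Step 1: if $\cT$ is cp-rigid, it is Hom-finite.} Since $\Psi$ is
cocontinuous and conservative, the functors $X*(-)*Y$ with $X,Y\in\mathcal P$ are
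compact projective generators of $\End(\cT)$. For $Z\in\mathcal P$, the compact
projective functor $\Hom(Z,-)\otimes Z$ is thus a retract of a finite sum of them.
By rigidity, $\mathcal P$ is closed under $*$. Evaluating at $Z$ shows that
$\Hom(Z,Z)\otimes Z$ is compact, so $\Hom(Z,Z)$ is finite-dimensional.

\emph{Step 2: reduction to the semisimple case.} Now $\mathcal P$ is a
Krull--Schmidt category. In each of our three module categories, an object $X$ has
a largest semisimple quotient $\overline X$, namely its quotient by the radical.
We have $\overline{X\boxtimes Y}=\overline X\boxtimes\overline Y$, and
$\overline{\id}$ is the functor $X\mapsto\overline X$.

By Lemma \ref{lem:monadic} and its proof, $\End(\cT)$ is the category of
$G$-equivariant objects of $\cT^e$. Here $\Psi$ is the forgetful functor and
$\Phi$ is induction. The functor $\Psi$ preserves semisimple objects: the object
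underlying a simple equivariant object is finitely generated, so its radical is a
proper equivariant subobject, and is zero. The functor $\Phi$ preserves semisimple
objects by averaging over $G$. By adjunction, $\Phi$ then commutes with
$X\mapsto\overline X$. Applying this to $\one\boxtimes\one$, we find that
\[ X\longrightarrow\overline\one*X*\overline\one \]
is the projection onto $\overline X$, for every $X\in\cT$.

If $X$ is semisimple, the epimorphisms $X\to\overline\one*X$ and
$X\to X*\overline\one$ are therefore invertible. Hence $\overline\one$ is an
idempotent algebra whose bimodules are the semisimple objects. By Proposition
\ref{prop:bimodules}, we may replace $\cT$ by this nonzero semisimple Azumaya
algebra. A simple summand of the unit is again an idempotent algebra. Passing to
its bimodules, we may assume moreover that $\one$ is simple.

\emph{Step 3: conclusion.} Let $X\in\cT$ be simple. The functors $X*(-)$ and
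$(-)*X$ agree on the simple object $\one$. As $\cT$ is semisimple, there is a
nonzero natural transformation between them. Since $\theta$ is invertible,
\[ 0\neq\Hom\bigl(\Phi(X\boxtimes\one),\Phi(\one\boxtimes X)\bigr)
   \cong\bigoplus_{g\in G}\Hom(X,b_g)\otimes\Hom(\one,b_g^{-1}*X). \]
So $X\cong b_g$ for some $g$, and $\cT$ is a fusion category. By Proposition
\ref{prop:trivialization} and (M2), its center is $\cB$. Thus the Witt class of
$\cB$ vanishes.
\end{proof}

\subsection{Morita classes without rigid representatives}

\begin{cor}\label{cor:rigid}
For each nonempty finite set $S$ of primes with $|S|$ even, let $\cT_S$ be a
tensor category given by Theorem \ref{thm:main} for the metric group $G_S$. The
$\cT_S$ are fully dualizable and pairwise Morita inequivalent. None of them is
Morita equivalent to a cp-rigid or Hom-finite tensor category.
\end{cor}

\begin{proof}
A Morita equivalence $\mathcal M$ between $\cT_S$ and a tensor category $\cT$
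identifies both Drinfeld centers with the bimodule endofunctors of $\mathcal M$,
and the resulting equivalence of centers is braided. The centers of the $\cT_S$
are pairwise inequivalent, which proves the first claim.

The same identification gives $\cT$ a central structure for which $\mathcal M$ is
a $2$-morphism of $\BrTens$. Adjoints of $2$-morphisms lift from $\Tens$
(\cite[Proposition 5.17]{BJS}; see \cite[Section 3.1]{SSS} for general
$\E_n$-algebras), and invertibility of the unit and counit can be checked on the
underlying functors. So $\mathcal M$ is invertible in $\BrTens$, and $\cT$ is an
equivalence from the category of $G_S$ to $\Vect$. Since $G_S$ is nonzero and
anisotropic, Theorem \ref{thm:rigid} shows that $\cT$ is neither cp-rigid nor
Hom-finite.
\end{proof}

\begin{thebibliography}{DMNO}

\bibitem[BZFN]{BZFN} D. Ben-Zvi, J. Francis, D. Nadler, \emph{Integral transforms
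and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BJS]{BJS} A. Brochier, D. Jordan, N. Snyder, \emph{On dualizability of
braided tensor categories}, Compos. Math. 157 (2021); arXiv:1804.07538.

\bibitem[BJSS]{BJSS} A. Brochier, D. Jordan, P. Safronov, N. Snyder,
\emph{Invertible braided tensor categories}, Algebr. Geom. Topol. 21 (2021);
arXiv:2003.13812.

\bibitem[BV]{BV} P. Bustillo Vazquez, \emph{Fully-dualizable and invertible
$\mathcal E_n$-algebras}, arXiv:2603.05688.

\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych, V. Ostrik, \emph{The
Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677
(2013).

\bibitem[DS]{DS} T. D\'ecoppet, M. Stroi\'nski, \emph{Finite pre-tensor categories
that are Morita equivalent to finite tensor categories}, arXiv:2604.10753.

\bibitem[DSPS]{DSPS} C. Douglas, C. Schommer-Pries, N. Snyder, \emph{Dualizable
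tensor categories}, Mem. Amer. Math. Soc. 268 (2020).

\bibitem[FHLT]{FHLT} D. Freed, M. Hopkins, J. Lurie, C. Teleman, \emph{Topological
quantum field theories from compact Lie groups}, in: A celebration of the
mathematical legacy of Raoul Bott, Amer. Math. Soc., 2010.

\bibitem[FST]{FST} D. Freed, C. Scheimbauer, C. Teleman, \emph{Fully local
Reshetikhin--Turaev theories}, arXiv:2601.05518.

\bibitem[FT]{FT} D. Freed, C. Teleman, \emph{Gapped boundary theories in three
dimensions}, Comm. Math. Phys. 388 (2021).

\bibitem[Hau]{Hau} R. Haugseng, \emph{The higher Morita category of
$\E_n$-algebras}, Geom. Topol. 21 (2017).

\bibitem[Hen]{Hen} A. Henriques, \emph{What Chern--Simons theory assigns to a
point}, Proc. Natl. Acad. Sci. USA 114 (2017).

\bibitem[HKM]{HKM} M. Hoshino, Y. Kato, J.-I. Miyachi, \emph{On $t$-structures and
torsion theories induced by compact objects}, J. Pure Appl. Algebra 167 (2002).

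\bibitem[JFS]{JFS} T. Johnson-Freyd, C. Scheimbauer, \emph{(Op)lax natural
transformations, twisted quantum field theories, and ``even higher'' Morita
categories}, Adv. Math. 307 (2017).

\bibitem[Lur]{Lur} J. Lurie, \emph{On the classification of topological field
theories}, Current Developments in Mathematics 2008, Int. Press, 2009.

\bibitem[HA]{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem[MH]{MH} J. Milnor, D. Husemoller, \emph{Symmetric bilinear forms},
Springer, 1973.

\bibitem[Muk]{Muk} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its
application to Picard sheaves}, Nagoya Math. J. 81 (1981).

\bibitem[Mum]{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University Press,
1970.

\bibitem[Orl]{Orl} D. Orlov, \emph{Remarks on generators and dimensions of
triangulated categories}, Mosc. Math. J. 9 (2009).

\bibitem[Pol]{Pol} A. Polishchuk, \emph{Symplectic biextensions and a
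generalization of the Fourier--Mukai transform}, Math. Res. Lett. 3 (1996).

\bibitem[PS]{PS} A. Polishchuk, A. Schwarz, \emph{Categories of holomorphic vector
bundles on noncommutative two-tori}, Comm. Math. Phys. 236 (2003).

\bibitem[Sch]{Sch} P. Schauenburg, \emph{The monoidal center construction and
bimodules}, J. Pure Appl. Algebra 158 (2001).

\bibitem[SSS]{SSS} C. Scheimbauer, P. Steffens, W. Stewart, \emph{On dualizability
and invertibility in the higher Morita category}, arXiv:2607.16953.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{A course in arithmetic}, Springer, 1973.

\bibitem[Ste]{Ste} G. Stefanich, \emph{Classification of fully dualizable linear
categories}, arXiv:2307.16337.

\bibitem[Tho]{Tho} T. Thomas, \emph{The Maslov index as a quadratic space}, Math.
Res. Lett. 13 (2006).

\bibitem[Wall]{Wall} C. T. C. Wall, \emph{Quadratic forms on finite groups, and
related topics}, Topology 2 (1963).

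\end{thebibliography}
\end{document}
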